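# Periodic parabolic equations without Floquet solutions, and doubly exponential convergence on moving hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge2$ we construct scalar uniformly parabolic equations of second order, with smooth time-periodic coefficients, that have no Floquet solution. For real coefficients we construct equations whose only Floquet solution is the principal one. The examples are posed on the sphere, or on a ball with Dirichlet or Neumann conditions. As a consequence, there is a periodically moving convex hypersurface in $\mathbb R^{n+1}$ on which every solution of the advection-diffusion equation approaches a periodic solution at a doubly exponential rate. No faster type of convergence is possible.

## 1. Introduction

We study the long-time behaviour of the advection-diffusion equation
$$\Delta_{\Gamma(t)}u-u\,\nabla_{\Gamma(t)}\cdot v-\partial^\bullet u=f \tag{1.1}$$
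on a closed hypersurface $\Gamma(t)\subset\mathbb R^{n+1}$. The velocity $v$ is the sum of the normal velocity of $\Gamma(t)$ and a tangential advective field, and $\partial^\bullet$ is the derivative along its flow. We take $\Gamma$, $v$ and $f$ to be smooth and $T$-periodic, with
$$\int_0^T\!\!\int_{\Gamma(t)}f\,d\sigma\,dt=0. \tag{1.2}$$
For motions in which the material points return after one period, Elliott and Fritz [8] proved that each mass is carried by exactly one periodic solution. They were motivated in part by computations in which other solutions approached it rapidly.

Floquet theory predicts the rate of this convergence. Consider a uniformly parabolic scalar equation with $T$-periodic coefficients, given in local coordinates by
$$w_t=a^{ij}\partial_i\partial_jw+b^i\partial_iw+\mathfrak c\,w , \tag{1.3}$$
where $(a^{ij})$ is real. A *Floquet solution* is a nonzero solution with $w(t+T)=\mu w(t)$ for some multiplier $\mu\in\mathbb C\setminus\{0\}$. The multipliers are the nonzero eigenvalues of the period map $U:w(0)\mapsto w(T)$. For real coefficients the Krein–Rutman theorem provides a principal multiplier [10]. For (1.1) it equals $1$, and the next multiplier should give the rate of convergence. For real equations on an interval there is indeed a full Floquet theory [4].

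Our main result, Theorem 3.4, is that for $n\ge2$ there need not be a second multiplier. If the lower order coefficients are complex, there need not be any multiplier. For (1.1) we obtain in Theorem 3.5 a smooth periodic motion for which every solution satisfies
$$\|u(t)-u_*(t)\|_{L^2}\le C\exp(-c\,2^{t/T})\,\|u(0)-u_*(0)\|_{L^2},$$
where $u_*$ is the periodic solution of the same mass.

Existence and completeness of Floquet solutions for parabolic equations is an old problem; see Kuchment [13, Chapter 5] and [14, Section 9]. Equations without Floquet solutions were first found among abstract equations in Hilbert space [13, 7]. Kostianko and Zelik [11] gave an example among differential equations. It is a system on the circle, and its solutions decay like $e^{-ct^3}$. We know of no earlier scalar example. Without periodicity in time, individual solutions with doubly exponential decay were constructed for bounded drifts by Krymskii, Logunov and Pagano [12] and by Rowan [17]. Here this rate holds with smooth periodic coefficients, and for all initial data at once.

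The principal part of our equations depends on time, and the proof needs this. We therefore do not settle Kuchment's question for a fixed Laplacian with a periodic potential. The velocity in Theorem 3.5 is periodic, but we do not claim that it is divergence-free or that its trajectories are closed. Closed trajectories are obtained if a general zero-order term is allowed in (1.1), as in [8]; see Lemma 2.1(a).

The hypersurface alternates between a long thin shape and an oblate one. The two diffusion operators commute, but they order their eigenfunctions differently. In each phase a small potential converts the rapidly decaying eigenfunctions exactly into slowly decaying ones, which decay rapidly in the next phase. Exchanging modes through anisotropy and small couplings goes back to Pliś [16] and Miller [15], and building a shift from two half periods is the scheme of [7, 11]. The difficulty here is that one scalar potential must perform infinitely many exchanges in the same period, and each of them disturbs all the others. We overcome it by a quantitative controllability theorem for the whole propagator, applied on nested time intervals.

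Section 2 contains the geometric setting and three lemmas on operators. Section 3 states the results in the order in which they depend on each other, and Section 4 proves them. An estimate for the heat kernel is deferred to the Appendix.

## 2. Preliminaries

Throughout, $n\ge2$ and $\mathbb K$ is $\mathbb R$ or $\mathbb C$. Positive constants $C,c$ may change from line to line.

### 2.1. Spherical harmonics

We treat three cases together. Either $\mathcal M=S^n$, or $\mathcal M$ is the hemisphere $\{x_{n+1}\ge0\}$ with the Neumann or the Dirichlet condition. Functions on the hemisphere are identified with their even or odd extensions, respectively. Put $H=L^2(\mathcal M;\mathbb K)$ and
$$R_{ij}=x_i\partial_j-x_j\partial_i,\qquad \Omega=\sum_{1\le i<j\le n}R_{ij}^2 .$$

We recall some standard facts [6]. The space $H$ has an orthonormal basis of spherical harmonics $e_\alpha$, which we call *modes*, with
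$$-\Delta e_\alpha=l_\alpha(l_\alpha+n-1)e_\alpha,\qquad -\Omega e_\alpha=m_\alpha(m_\alpha+n-2)e_\alpha,\qquad 0\le m_\alpha\le l_\alpha .$$
The multiplicity of a pair $(l,m)$ is $1$ for $m=0$, and is comparable to $(1+m)^{n-2}$ in general. In the Neumann case only even $l-m$ occur, and in the Dirichlet case only odd $l-m$. For $\mathbb K=\mathbb C$ we also arrange that $R_{12}e_\alpha=i\nu_\alpha e_\alpha$. Then $|\nu_\alpha|\le m_\alpha$, and $\nu=m$ occurs for each pair $(l,m)$.

The *ground mode* $e_0\ge0$ has $(l,m)=(l_0,0)$, where $l_0=1$ in the Dirichlet case and $l_0=0$ otherwise.

We also fix an orthonormal basis of $L^2(\mathcal M)$ consisting of real spherical harmonics, even in $x_{n+1}$ if $\mathcal M$ is the hemisphere. Its elements are called *profiles*. The product of a profile of degree $l'$ and a mode of degree $l$ is a combination of modes with degrees between $|l'-l|$ and $l'+l$.

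A polynomial $q$ of degree at most $L$ on $S^n$, with $L\ge1$, satisfies
$$\|q\|_\infty\le CL^{n/2}\|q\|_2,\qquad \|q\|_{C^j}\le C_jL^j\|q\|_\infty,\qquad \|q\|_\infty\le (C/r)^{2L}\sup_{B_r}|q| \tag{2.1}$$
for every ball $B_r$ of radius $r\le1$. The last estimate is the Remez inequality for an arc [2], applied on the great circles through the centre of the ball.

### 2.2. A commuting family of operators

For $\gamma\ge-\frac14$ and $\kappa\ge0$, with $\kappa=0$ if $\mathbb K=\mathbb R$, let
$$A=A(\gamma,\kappa)=-\Delta-\gamma\Omega+i\kappa R_{12}+1+\kappa^2 .$$
This operator is elliptic and self-adjoint. The modes are its eigenfunctions, with eigenvalues
$$\lambda_\alpha=l_\alpha(l_\alpha+n-1)+\gamma m_\alpha(m_\alpha+n-2)-\kappa\nu_\alpha+1+\kappa^2 .$$
Thus $1+\frac12l_\alpha^2\le\lambda_\alpha\le C(1+l_\alpha)^2$. We write $P_{\le\Lambda}$ and $P_{\ge\Lambda}$ for the spectral projections of $A$, and $P_W$ for the orthogonal projection onto a subspace $W$.

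The kernel $p_s$ of $e^{-sA}$ obeys the classical bound
$$|p_s(x,y)|\le Cs^{-n/2}e^{-c|x-y|^2/s},\qquad 0<s\le1. \tag{2.2}$$
This follows from the parametrix construction [9, Chapter 9] and, on the hemisphere, from reflection.

A *potential* is a smooth $\mathbb K$-valued function of $(x,t)$, even in $x_{n+1}$ in the hemisphere cases. All our examples have the form
$$w_t=-A(\gamma(t),\kappa(t))\,w+Vw . \tag{2.3}$$
The solution operator of (2.3) across a time interval is called its *propagator*. It is compact, and its norm is at most $1$ if $|V|\le1$.

### 2.3. Reformulation on a moving hypersurface

Write $x=(x',z)\in S^n$, $z=\cos\theta$ and $\omega=1-z^2$. Define
$$X_\gamma(x)=\Big(\frac{x'}{\sqrt{1+\gamma\omega}},\,Z_\gamma(z)\Big),\qquad Z_\gamma'(z)=\Big(\frac{1+3\gamma+3\gamma^2\omega+\gamma^3\omega^2}{(1+\gamma\omega)^3}\Big)^{1/2},\qquad Z_\gamma(0)=0 .$$
For $\gamma\ge-\frac14$ the function $Z'_\gamma$ is smooth and positive on $[-1,1]$. Hence $X_\gamma$ is an embedding, and it depends smoothly on $\gamma$. Differentiation shows that the induced metric is
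$$g=d\theta^2+r(\theta)^2g_{S^{n-1}},\qquad r(\theta)=\frac{\sin\theta}{\sqrt{1+\gamma\sin^2\theta}} .$$
For $\gamma>0$ this is a Cheeger deformation [3] of the round metric. Since
$$r''=-\sin\theta\,(1+\gamma\omega)^{-5/2}\big(1+\gamma\omega+3\gamma(1-\omega)\big)<0\quad\text{on }(0,\pi),$$
the image is a strictly convex hypersurface of revolution.

Let $\rho$ be the density of the volume of $g$ with respect to the round volume. As $r^{-2}=\sin^{-2}\theta+\gamma$, we have
$$(\Delta+\gamma\Omega)w=\rho\operatorname{div}_g(\rho^{-1}\nabla_gw). \tag{2.4}$$

**Lemma 2.1.** *Let $\mathcal M=S^n$, $\mathbb K=\mathbb R$, $X=X_{\gamma(t)}$ and $\Gamma(t)=X(S^n)$.*

*(a) The substitution $u\circ X=\rho^{-1/2}w$ turns (2.3) into $\Delta_{\Gamma(t)}u-\mathfrak cu-\partial^\bullet u=0$, with a smooth function $\mathfrak c$ and with $v\circ X=X_t$.*

*(b) Let $h>0$ solve the adjoint equation $-h_t=-Ah+Vh$. The substitution $u\circ X=hw/\rho$ turns (2.3) into (1.1), with $f=0$ and*
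$$v\circ X=X_t+dX(b),\qquad b=\nabla_g(2\log h-\log\rho).$$

*Proof.* For (a), insert the substitution into (2.4); the first order terms cancel. For (b), put $\tilde u=hw/\rho$. By (2.4),
$$(\rho\tilde u)_t=\rho\operatorname{div}_g\big(\rho^{-1}(h\nabla_gw-w\nabla_gh)\big)=\rho\operatorname{div}_g(\nabla_g\tilde u-\tilde u\,b).$$
This is (1.1), because $\partial^\bullet u$ pulls back to $\tilde u_t+d\tilde u(b)$ and $\nabla_{\Gamma(t)}\cdot v$ pulls back to $\rho_t/\rho+\operatorname{div}_gb$. $\square$

### 2.4. Singular vectors of propagators

In this subsection $A$ is fixed. Let $\Theta\ge1$, $\Lambda\ge100$ and $0<\tau\le\Theta/2$, and put
$$E=\Lambda\Theta,\qquad \varepsilon=e^{-\Lambda\tau/50}\ge e^{-E/100}.$$
Let $K$ be the propagator across $[0,t_*]$, where $\Theta\le t_*\le1.01\,\Theta$. We assume that $|V|\le1/t_*$ and that $V=0$ on $[0,\tau]$ and on $[t_*-\tau,t_*]$. Then $K^*$ is a propagator of the same kind, with potential $\overline{V}(\cdot,t_*-t)$.

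**Lemma 2.2.** *Let $Q_1$ be the spectral projection of $(K^*K)^{1/2}$ for $[e^{-0.9E},\infty)$, and let $Q_2$ be that of $(KK^*)^{1/2}$ for $[0,e^{-0.1E})$. Then*
$$\|P_{\ge\Lambda}Q_1\|\le\varepsilon,\qquad \|P_{\le\Lambda/20}\,Q_2\|\le\varepsilon .$$

*Proof.* We use the Dirichlet quotient, as in [1]. Let $w$ be a nonzero solution of the equation with propagator $K^*$, whose potential we again call $V$. Put $N=\langle Aw,w\rangle/\|w\|^2$. For $t>0$,
$$N'=\frac{-2\|(A-N)w\|^2+2\operatorname{Re}\langle Vw,(A-N)w\rangle}{\|w\|^2}\le\frac1{2t_*^2},\qquad \big|(\log\|w\|)'+N\big|\le\|V(t)\|_\infty .$$
In particular $w$ never vanishes, and $N$ increases by at most $1$ between any two times.

The mean $\bar N$ of $N$ over $[0,t_*]$ differs from $t_*^{-1}\log(\|w(0)\|/\|w(t_*)\|)$ by at most $1$. The mean of $N$ over $[t_*-\tau,t_*]$ is at most $\bar N+1$, and its mean over $[0,\tau]$ is at least $\bar N-1$.

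A unit vector $\xi\in\operatorname{ran}Q_1$ equals $w(t_*)$ for a solution with $\|w(0)\|\le e^{0.9E}$. Hence $\|w(t_*-\tau)\|\le e^{(0.9\Lambda+2)\tau}$. As $\xi=e^{-\tau A}w(t_*-\tau)$, we get $\|P_{\ge\Lambda}\xi\|\le e^{-(0.1\Lambda-2)\tau}\le\varepsilon$.

For a unit vector $\xi\in\operatorname{ran}Q_2$, take $w(0)=\xi$. Then $\bar N\ge0.099\Lambda-1$, and so
$$e^{-\Lambda\tau/20}\|P_{\le\Lambda/20}\,\xi\|\le\|e^{-\tau A}\xi\|\le e^{-(0.099\Lambda-2)\tau}\le e^{-0.07\Lambda\tau}.\qquad\square$$

It follows that a small change of a rapidly decaying space makes $K$ send it close to a slowly decaying one, even under linear constraints.

**Lemma 2.3.** *Let $F\subset\operatorname{ran}P_{\ge\Lambda}$, $G\subset\operatorname{ran}P_{\le\Lambda/20}$ and $W\subset H$ be finite-dimensional subspaces with $\dim G\ge\dim F+\dim W$. Suppose that each $w\in W$ equals $K^*h$ for some $h$ with $\|h\|\le e^{0.6E}\|w\|$. Then there are linear maps $I:F\to W^\perp$ and $Y:F\to G$ such that, for $\xi\in F$,*
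$$\|I\xi-\xi\|\le3\varepsilon\|\xi\|,\qquad \|Y\xi\|=e^{-0.2E}\|\xi\|,\qquad\|KI\xi-Y\xi\|\le3\varepsilon\|Y\xi\| .$$

*Proof.* Let $I_0$ be the restriction of $1-Q_1$ to $F$. By Lemma 2.2 it is within $\varepsilon$ of the inclusion, and $\|KI_0\|\le e^{-0.9E}$. The hypothesis on $W$ then gives $\|P_WI_0\|\le e^{-0.3E}$.

The singular value decomposition yields an operator $B$ with $KB=1-Q_2$ and $\|B\|\le e^{0.1E}$. The kernel of $P_WB|_G$ has dimension at least $\dim F$. Let $Y$ be $e^{-0.2E}$ times an isometry of $F$ into this kernel, and put
$$I=(1-P_W)I_0+BY .$$
Then $I$ maps into $W^\perp$ and is within $\varepsilon+e^{-0.3E}+e^{-0.1E}$ of the inclusion. By Lemma 2.2 again,
$$\|KI-Y\|\le e^{-0.9E}+e^{-0.3E}+\varepsilon e^{-0.2E}\le 3\varepsilon e^{-0.2E}.\qquad\square$$

### 2.5. From approximate to exact relations

For a bounded operator $K$ we write $K_+=K$ and $K_-=K^*$.

**Lemma 2.4.** *Let $F\subset H$ be finite-dimensional and $\epsilon\le\frac12$. Suppose that linear maps $I_\pm:F\to H$ and $Y_\pm:F\to F^\perp$ satisfy*
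$$\|I_\pm\xi-\xi\|\le\epsilon\|\xi\|,\qquad\|K_\pm I_\pm\xi-Y_\pm\xi\|\le\epsilon\|Y_\pm\xi\|\qquad(\xi\in F), \tag{2.5}$$
*and that $KI_+F\perp I_-F$. Then there are operators $S_\pm$ of norm at most $3\epsilon$ such that $\hat K=(1+S_-)^*K(1+S_+)$ satisfies $\hat K_\pm|_F=Y_\pm$.*

*Proof.* Let $W=K^*I_-F$. Define $B(K^*I_-\xi)=Y_-\xi-K^*I_-\xi$, and $B=0$ on $W^\perp$. By (2.5), $B$ is well defined and $\|B\|\le2\epsilon$. Put
$$S_+=B^*+(1-P_W)(I_+-1)P_F .$$
On $W$ we have $S_+^*=B$, so $(1+S_+)^*K^*I_-=Y_-$.

For $\xi\in F$ and $w\in W$, the two orthogonality assumptions give
$$\langle B^*\xi,w\rangle=-\langle\xi,w\rangle=\langle I_+\xi-\xi,w\rangle .$$
Since $B^*$ maps into $W$, this means $B^*\xi=P_W(I_+\xi-\xi)$. Hence $(1+S_+)\xi=I_+\xi$.

By symmetry there is $S_-$ with $(1+S_-)^*KI_+=Y_+$ and $(1+S_-)|_F=I_-$. These four identities prove the lemma. $\square$

## 3. Floquet solutions: Results

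The first result says that a scalar potential can imitate any small operator, local or not. The error is much smaller than the permitted size of that operator.

**Proposition 3.1 (Control of the propagator).** *Fix $A$. There are constants $E_*,C_0,C_1,\dots$ with the following property. Let $E\ge E_*$ and $\tau\ge E^{-0.1}$, and let $S$ be an operator on $H$ with $\|S\|\le\exp(-E^{0.8})$. Then there is a potential $V$, compactly supported in $\mathcal M\times(0,2\tau)$, whose propagator $U_V$ across $[0,2\tau]$ satisfies*
$$\big\|U_V-e^{-\tau A}(1+S)e^{-\tau A}\big\|\le\exp(-E^{1.2}),$$
*and $\|V\|_{C^j}\le C_j\exp(-E^{0.7})$ for all $j\ge0$.*

Applying this infinitely often, we can prescribe a pattern of exact zeros in the matrix of a propagator. Let $\mathcal F$ and $\mathcal S$ be disjoint sets of modes, thought of as fast and slow. We call $(\mathcal F,\mathcal S)$ *admissible for $A$ with threshold* $\Lambda_1\ge100$ if the following two conditions hold.

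(i) For all $\Lambda\ge\Lambda_1/4$,
$$\#\{\beta\in\mathcal S:\Lambda/80<\lambda_\beta\le\Lambda/20\}\ge2\,\#\{\alpha\in\mathcal F:\lambda_\alpha<4\Lambda\}.$$

(ii) There is an injection $\pi$ of $\{\alpha\in\mathcal F:\lambda_\alpha<\Lambda_1\}$ into $\mathcal S$ with $\lambda_{\pi(\alpha)}<\lambda_\alpha$.

We write $\alpha\to\beta$ if $\alpha\in\mathcal F$, $\beta\in\mathcal S$, and either $\lambda_\alpha<\Lambda_1$ or $\lambda_\beta>\lambda_\alpha/320$.

**Proposition 3.2 (Exact exchange of modes).** *Let $(\mathcal F,\mathcal S)$ be admissible for $A$. There are $t_*>0$ and a potential $V$ on $\mathcal M\times\mathbb R$, with $|V|\le1$ and $V=0$ for $t\notin(0,t_*)$, whose propagator $K$ across $[0,t_*]$ has the following property. For every $\alpha\in\mathcal F$,*
$$Ke_\alpha,\ K^*e_\alpha\in\operatorname{span}\{e_\beta:\alpha\to\beta\}.$$

Next we find two operators for which the roles of fast and slow modes are reversed. For $0<\delta<\frac12$ let
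$$\mathcal I=\{\alpha:m_\alpha>\delta l_\alpha\}.$$
Let $\mathcal J$ consist of all other modes if $\mathbb K=\mathbb C$, and of all other modes except the ground mode if $\mathbb K=\mathbb R$.

**Proposition 3.3.** *There are $\delta$, two operators $A_1,A_2$ of the family in Section 2.2, a set $\mathcal J'\subset\mathcal J$ and a number $q>0$ such that:*

*(a) $(\mathcal I,\mathcal J')$ is admissible for $A_1$, and $\alpha\to\beta$ implies $1+l_\beta\ge(2/q)(1+l_\alpha)$;*

*(b) $(\mathcal J,\mathcal I)$ is admissible for $A_2$, and $\alpha\to\beta$ implies $1+l_\beta\ge q(1+l_\alpha)$.*

One period made of these two phases therefore doubles the frequency. This gives the main theorem.

**Theorem 3.4.** *Let $n\ge2$. On $S^n$, and on the closed unit ball of $\mathbb R^n$ with either the Dirichlet or the Neumann condition, there are uniformly parabolic equations (1.3) with $C^\infty$ time-periodic coefficients of each of the following two kinds. The norms are operator norms on $L^2$.*

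*(a) The lower order coefficients are complex, and the period map satisfies*
$$\|U^N\|\le C\exp(-c\,2^N)\qquad(N\ge1).$$
*In particular, the equation has no Floquet solution.*

*(b) All coefficients are real, and there are $\mu>0$ and a projection $\Pi$ of rank one such that*
$$\|\mu^{-N}U^N-\Pi\|\le C\exp(-c\,2^N)\qquad(N\ge1).$$
*In particular, the spectrum of $U$ is $\{0,\mu\}$, and every Floquet solution is a multiple of the principal one.*

Lemma 2.1 carries this over to the conservation law (1.1).

**Theorem 3.5.** *Let $n\ge2$ and $T>0$.*

*(a) There is a smooth $T$-periodic family of closed strictly convex hypersurfaces of revolution $\Gamma(t)\subset\mathbb R^{n+1}$, with a smooth $T$-periodic velocity $v$, for which the following holds. For every smooth $T$-periodic $f$ satisfying (1.2), equation (1.1) has exactly one $T$-periodic solution $u_*$ with any prescribed initial mass. Every solution $u$ with the same initial mass satisfies*
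$$\|u(t)-u_*(t)\|_{L^2(\Gamma(t))}\le C\exp(-c\,2^{t/T})\,\|u(0)-u_*(0)\|_{L^2(\Gamma(0))}\qquad(t\ge0),$$
*where $C$ and $c$ depend only on the motion.*

*(b) For any smooth periodic motion of a closed hypersurface, and any two distinct smooth solutions $u_1,u_2$ of (1.1), there is $C$ such that $\|u_1(t)-u_2(t)\|_{L^2(\Gamma(t))}\ge\exp(-Ce^{Ct})$ for $t\ge0$.*

Part (b) is a classical type of bound [1]. We include it to show that the rate in (a) is optimal up to constants.

## 4. Floquet solutions: Proofs

**Proof of Proposition 3.1.** The potential will consist of short pulses of high spatial frequency. These act on low frequencies only at second order. Controlling by second order terms and concluding by a fixed point theorem is the power series method described in [5, Chapter 8].

Let $k=\lceil E^{0.7}\rceil$, and let $P$ be the projection onto the modes of degree at most $k$. Let $\mathcal B$ be the space of operators $B=PBP$, with the Hilbert–Schmidt inner product. Its dimension is $D\le Ck^{2n}$. Put $s=k^{-2n-10}$, and let $\mathcal P$ be the finite set of profiles with degrees in $(k^{n+3},k^{n+7}]$. In the Appendix we prove that, for large $k$,
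$$\max_{\varphi,\psi\in\mathcal P}\big|\langle P\psi e^{-sA}\varphi P,B\rangle_{HS}\big|\ge k^{-Ck}\|B\|_{HS}\qquad(B\in\mathcal B). \tag{4.1}$$

*Step i) A basis of $\mathcal B$.* Put $t_0=k^{-2}$ and $t_i=it_0/(D+1)$ for $1\le i\le D$. For each $i$ consider the family
$$M_i(\varphi,\psi)=e^{(t_i+s)A}P\psi e^{-sA}\varphi Pe^{-t_iA},\qquad\varphi,\psi\in\mathcal P .$$
Since $\|e^{\pm tA}P\|\le C$ for $0\le t\le t_0$, each family satisfies an estimate of the form (4.1). In particular each family spans $\mathcal B$, so there are bases with one member from each family.

As in Auerbach's lemma, choose such a basis $M_i=M_i(\varphi_i,\psi_i)$ whose determinant has maximal modulus. Let $(B_i)$ be the dual basis. Replacing $M_i$ by $M_i(\varphi,\psi)$ multiplies the determinant by $\langle M_i(\varphi,\psi),B_i\rangle_{HS}$. This number therefore has modulus at most $1$ for all $\varphi,\psi$, and hence
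$$\|B_i\|_{HS}\le k^{Ck}. \tag{4.2}$$

*Step ii) The pulses.* Let $\eta=\exp(-E^{0.72})$ and $a=\exp(-E^{0.75})$. Fix $0\le\chi\in C_c^\infty(0,1)$ with integral $1$, and put $\chi_\eta(t)=\eta^{-1}\chi(t/\eta)$. For $z\in\mathbb K^D$ with $\max|z_i|\le1$ define
$$V_z=\sum_{i=1}^D\Big[\chi_\eta(t-t_i)\big(a\varphi_i-\tfrac12a^2\varphi_i^2\big)+\chi_\eta(t-t_i-s)\big(az_i\psi_i-\tfrac12a^2z_i^2\psi_i^2\big)\Big].$$
The pulses have disjoint supports in $(0,t_0)$. By (2.1), $\int\|V_z\|_\infty\,dt\le ak^C$ and
$$\|V_z\|_{C^j}\le C_j'\,a\,(k^C/\eta)^{j+1}\le C_j\exp(-E^{0.7}).$$

Let $U_z$ be the propagator across $[0,t_0]$. We expand $e^{t_0A}PU_zP$ in powers of $a$ by iterating Duhamel's formula. The terms of order three and higher total $O(a^3k^C)$. The terms of order one vanish, because $P\varphi P=0$ for $\varphi\in\mathcal P$.

In the terms of order two, all operators act on polynomials of degree at most $k^C$. Moving a time variable by $\eta$ therefore causes an error $O(a^2\eta k^C)$. There are three kinds of term with two factors.

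- Both factors come from the same pulse. For the pulse at $t_i$ this gives $\frac12a^2e^{t_iA}P\varphi_i^2Pe^{-t_iA}$, up to the error just described. It is cancelled by the term $-\frac12a^2\varphi_i^2$ in $V_z$. The same holds at $t_i+s$.
- The factors come from the pulses at $t_i$ and $t_i+s$. This gives $a^2z_iM_i$, up to the same error.
- The factors have different indices $i$. They are then separated by a time at least $ck^{-2n-2}$, during which only degrees above $\frac12k^{n+3}$ are present. These terms total $O(a^2k^Ce^{-ck^4})$.

Using (4.2), we obtain
$$e^{t_0A}PU_zP=P+a^2\sum_i\big(z_i+r_i(z)\big)M_i,$$
where the $r_i$ are continuous and $|r_i|\le\eta k^{Ck}$. As $k\log k=o(E^{0.72})$, we have $|r_i|\le\frac12$ for large $E$.

*Step iii) Conclusion.* Write $PSP=a^2\sum_i\zeta_iM_i$. By (4.2), $|\zeta_i|\le a^{-2}k^{Ck}\exp(-E^{0.8})\le\frac12$. Brouwer's theorem gives a fixed point of $z\mapsto\zeta-r(z)$. For this $z$,
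$$PU_zP=e^{-t_0A}P(1+S)P .$$
Let $V(t)=V_z(t-\tau)$. Then $U_V=e^{-(\tau-t_0)A}U_ze^{-\tau A}$, with $t_0\le\tau/2$ and $\|U_z\|\le1$. Inserting or removing the projections $P$ costs at most
$$C\|e^{-\tau A/2}(1-P)\|\le C\exp(-E^{1.3}/4).$$
This proves the proposition. $\square$

**Proof of Proposition 3.2.** For a large number $\Theta$ and $j\ge1$ put
$$\Lambda_j=4^{j-1}\Lambda_1,\qquad E_j=\Lambda_j\Theta,\qquad\tau_j=\frac{\Theta}{1000j^2},\qquad\varepsilon_j=e^{-\Lambda_j\tau_j/50}.$$
If $\Theta$ is large enough, then for all $j$
$$E_j\ge E_*,\qquad\tau_j\ge E_j^{-0.1},\qquad18\varepsilon_j\le\exp(-E_j^{0.8}),\qquad C_0\exp(-E_j^{0.7})\le\frac1{2\Theta}. \tag{4.3}$$
We increase $\Theta$ further below, always independently of $j$. Define
$$F_j=\operatorname{span}\{e_\alpha:\alpha\in\mathcal F,\ \Lambda_j\le\lambda_\alpha<4\Lambda_j\},\qquad G_j=\operatorname{span}\{e_\beta:\beta\in\mathcal S,\ \tfrac{\Lambda_j}{80}<\lambda_\beta\le\tfrac{\Lambda_j}{20}\}.$$
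Let $F_0$ be spanned by the modes of $\mathcal F$ with $\lambda_\alpha<\Lambda_1$, and $G_0$ by the modes of $\mathcal S$ with $\lambda_\beta\le\Lambda_1/80$. All these spaces are mutually orthogonal. With $F^j=F_0\oplus\dots\oplus F_j$, condition (i) gives $\dim G_j\ge2\dim F^j$ for $j\ge1$. It suffices to achieve $K_\pm F_i\subset G_i$ for all $i\ge0$.

We build the potential from the middle of the time interval outwards. At stage $j\ge0$ it is defined on an interval of length $\Theta+4(\tau_1+\dots+\tau_j)<1.01\,\Theta$, and $K^j$ denotes its propagator. We also construct linear maps $Y^j_\pm$ on $F^j$ that send $F_i$ into $G_i$ for each $i\le j$, such that for $\xi\in F^j$
$$\|K^j_\pm\xi-Y^j_\pm\xi\|\le e^{-2E_{j+1}}\|\xi\|,\qquad\|Y^j_\pm\xi\|\ge e^{-0.55E_{j+1}}\|\xi\|. \tag{4.4}$$

*Step i) The lowest modes.* Order $\mathcal F$ and $\mathcal S$ by increasing eigenvalue. We may assume that $\pi$ sends the $i$-th mode of $\mathcal F$ to the $i$-th mode of $\mathcal S$, since this map still lowers eigenvalues strictly. By (i) with $\Lambda=\Lambda_1/4$, its values are modes of $G_0$.

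For $e_\alpha\in F_0$ and $\beta=\pi(\alpha)$ let
$$Se_\alpha=e^{-(\lambda_\alpha-\lambda_\beta)(\Theta-2)/2}e_\beta,$$
and let $S$ vanish on all other modes. Consider
$$\hat K=e^{-A}(1-S^*)e^{-(\Theta-2)A}(1+S)e^{-A}.$$
In $\hat K_\pm e_\alpha$ the two multiples of $e_\alpha$ cancel, and
$$\hat K_\pm e_\alpha=\pm e^{-(\lambda_\alpha+\lambda_\beta)\Theta/2}e_\beta=:Y^0_\pm e_\alpha .$$
Here $(\lambda_\alpha+\lambda_\beta)/2\le0.55\Lambda_1$.

For large $\Theta$ we have $\|S\|\le e^{-c\Theta}\le\exp(-E_1^{0.8})$. Apply Proposition 3.1, with $\tau=1$ and $E=E_1$, to $S$ and to $-S^*$. Place the two potentials at the beginning and at the end, respectively, of an interval of length $\Theta$. Then $\|K^0-\hat K\|\le3\exp(-E_1^{1.2})$, which gives (4.4) for $j=0$.

*Step ii) The induction.* Let $j\ge1$, and omit the index $j$ from $\Lambda_j,E_j,\tau_j,\varepsilon_j$. Put
$$K=e^{-\tau A}K^{j-1}e^{-\tau A},\qquad Y_\pm=e^{-\tau A}Y^{j-1}_\pm e^{-\tau A}\quad\text{on }F^{j-1}.$$
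By (4.3), Section 2.4 applies to $K$ and to $K^*$. For $\xi\in F^{j-1}$ we have
$$\|K_\pm\xi-Y_\pm\xi\|\le e^{-2E}\|\xi\|,\qquad\|Y_\pm\xi\|\ge e^{-0.56E}\|\xi\|. \tag{4.5}$$
We now construct the data of Lemma 2.4 on $F^j$.

First, on $F^{j-1}$ let $I_-\xi=\xi$ and $I_+\xi=\xi-P_{W_0}\xi$, where $W_0=K^*F^{j-1}$. Then $KI_+F^{j-1}\perp I_-F^{j-1}$. For unit vectors $\xi,\xi'\in F^{j-1}$, (4.5) gives
$$|\langle\xi,K^*\xi'\rangle|\le e^{-2E},\qquad\|K^*\xi'\|\ge\tfrac12e^{-0.56E}.$$
Hence $\|P_{W_0}\xi\|\le2e^{-1.44E}$. Together with (4.5) and $\|K\|\le1$, this shows that (2.5) holds on $F^{j-1}$ with $\epsilon=\varepsilon$.

Second, apply Lemma 2.3 to $K^*$, $F_j$, $G_j$ and $W=KI_+F^{j-1}$. The hypothesis on $W$ holds because $\|I_+\xi\|\le2e^{0.56E}\|KI_+\xi\|$. This defines $I_-$ and $Y_-$ on $F_j$, with $I_-F_j\perp KI_+F^{j-1}$. The map $Y_-$ sends $F^{j-1}$ and $F_j$ into orthogonal spaces. So, for the minus sign, the lower bound in (4.5) holds on all of $F^j$, and so does (2.5) with $\epsilon=6\varepsilon$.

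Third, apply Lemma 2.3 to $K$, $F_j$, $G_j$ and $W=K^*I_-F^j$. This is allowed because $\|I_-\xi\|\le4e^{0.56E}\|K^*I_-\xi\|$ on $F^j$ and $\dim G_j\ge2\dim F^j$. It defines $I_+$ and $Y_+$ on $F_j$, with $KI_+F_j\perp I_-F^j$. The same bounds on $F^j$ follow for the plus sign.

The three orthogonality relations together say that $KI_+F^j\perp I_-F^j$. Lemma 2.4 gives $S_\pm$ of norm at most $18\varepsilon$ such that $\hat K=(1+S_-)^*K(1+S_+)$ satisfies $\hat K_\pm=Y_\pm$ on $F^j$. In particular, the errors left by the previous stage have been removed.

By (4.3), Proposition 3.1 applies to $S_+$ and to $S_-^*$. Call the resulting potentials $V$ and $V'$, and attach them before and after the current time interval. Then $K^j=U_{V'}K^{j-1}U_V$ satisfies
$$\|K^j-e^{-\tau A}\hat Ke^{-\tau A}\|\le3\exp(-E^{1.2})\le e^{-8E}.$$
The maps $Y^j_\pm=e^{-\tau A}Y_\pm e^{-\tau A}$ are bounded below by $e^{-0.57E}$. As $E_{j+1}=4E$, this proves (4.4).

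*Step iii) The limit.* The intervals increase to an interval of length $t_*<1.01\,\Theta$. The pieces of the potential have disjoint supports, and every fixed $C^r$ norm of the $j$-th piece tends to zero as $j\to\infty$. Their sum, extended by zero, is therefore smooth on $\mathcal M\times\mathbb R$.

Its propagator is $K=U'_jK^jU_j$, where $U_j$ and $U'_j$ are propagators across intervals whose lengths tend to zero. By Duhamel's formula, these operators and their adjoints converge strongly to the identity. Hence
$$\langle K_\pm e_\alpha,e_\beta\rangle=\lim_{j\to\infty}\langle K^j_\pm e_\alpha,e_\beta\rangle .$$
By (4.4) this limit is zero if $e_\alpha\in F_i$ and $e_\beta\notin G_i$. $\square$

**Proof of Proposition 3.3.** In this proof $C$ and $c$ depend only on $n$.

*Part (b).* Let $A_2=A(-\frac14,\kappa)$, with $\kappa=0$ if $\mathbb K=\mathbb R$ and $\kappa=n+3$ if $\mathbb K=\mathbb C$. Its eigenvalues lie between $\frac34l^2-C(1+l)$ and $l^2+C(1+l)$.

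For large $\Lambda$, the modes with $\Lambda/50\le l^2\le\Lambda/25$ and $m\ge l/2$ belong to $\mathcal I$ and have eigenvalues in $(\Lambda/80,\Lambda/20]$. There are at least $c\Lambda^{n/2}$ of them. On the other hand,
$$\#\{\alpha\in\mathcal J:\lambda_\alpha<4\Lambda\}\le C\Lambda^{n/2}\big(\Lambda^{-1/2}+\delta\big)^{n-1}.$$
Since $n\ge2$, we can fix $\Lambda_1$ so that (i) holds for all sufficiently small $\delta$.

Fix such a $\delta$ with $\delta\sqrt{2\Lambda_1}<1$. Then every mode of $\mathcal J$ with $\lambda_\alpha<\Lambda_1$ has $m=0$, and is determined by its degree $l$. We define $\pi$ on these modes as follows.

- If $\mathbb K=\mathbb R$, then $l>l_0$. Send $(l,0)$ to a mode $(l,m)$ with $m=l-l_0$. The eigenvalue drops by $\frac14m(m+n-2)>0$.
- If $\mathbb K=\mathbb C$, send $(l,0)$ to a mode $(l+1,m)$ with $\nu=m=l+1-l_0\ge\max(l,1)$. The eigenvalue changes by at most $2l+n-(n+3)m<0$.

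These modes have the required parity and belong to $\mathcal I$, so (ii) holds. The existence of $q$ follows because $\lambda_\alpha$ is comparable to $(1+l_\alpha)^2$.

*Part (a).* For a large $\gamma\ge\delta^{-2}$ let $A_1=A(\gamma,0)$, and take $\gamma$ as the threshold. Let $\mathcal J'$ consist of the modes with $m\le l/\sqrt\gamma$, except the ground mode. On $\mathcal I$ we have $\lambda_\alpha>\gamma m_\alpha^2\ge\gamma$, so (ii) is void.

Let $\Lambda\ge\gamma/4$. A mode of $\mathcal I$ with $\lambda_\alpha<4\Lambda$ has $m\le2\sqrt{\Lambda/\gamma}$ and $l<m/\delta$. There are at most $C\delta^{-1}(\Lambda/\gamma)^{n/2}$ such modes. For large $\gamma$, the modes with
$$\Lambda/50\le l^2\le\Lambda/25,\qquad m\le\frac{1}{20}\sqrt{\frac{\Lambda}{n\gamma}}$$
belong to $\mathcal J'$ and have eigenvalues in $(\Lambda/80,\Lambda/20]$. Their number is at least
$$c\sqrt\Lambda\,(\Lambda/\gamma)^{(n-1)/2}=c\sqrt\gamma\,(\Lambda/\gamma)^{n/2}.$$
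Thus (i) holds once $\delta\sqrt\gamma$ is large.

Finally, $\lambda_\beta\le C(1+l_\beta)^2$ on $\mathcal J'$, while $\lambda_\alpha\ge\frac14\gamma\delta^2(1+l_\alpha)^2$ on $\mathcal I$. So $\alpha\to\beta$ implies $1+l_\beta\ge c\,\delta\sqrt\gamma\,(1+l_\alpha)$. As $\delta$ and $q$ are already fixed, we can choose $\gamma$ with $c\,\delta\sqrt\gamma\ge2/q$. $\square$

**Proof of Theorem 3.4.** Stereographic projection maps the hemisphere conformally onto the ball and preserves both boundary conditions. It therefore suffices to work on $\mathcal M$.

Let $K_1$ and $K_2$ be the propagators that Proposition 3.2 gives for the two pairs of Proposition 3.3. One period of (2.3) consists of these two phases, each followed by an interval of length $1$. On these intervals $V=0$, and $(\gamma,\kappa)$ moves smoothly to its value in the next phase, being constant near the endpoints. The coefficients are then smooth and periodic, and
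$$U=D_2K_2D_1K_1 .$$
The operators $D_1,D_2$ are diagonal in the basis of modes, with entries in $(0,e^{-1-l_\alpha^2/2}]$. All four factors have norm at most $1$.

Let $H_{\mathcal I}(L)$ be the closed span of the modes of $\mathcal I$ with $1+l\ge L$, and define $H_{\mathcal J}(L)$ likewise. Propositions 3.2 and 3.3 give
$$UH_{\mathcal I}(L)\subset H_{\mathcal I}(2L),\qquad U^*H_{\mathcal J}(L)\subset H_{\mathcal J}(2L). \tag{4.6}$$
Let $P_{\mathcal I}$ and $P_{\mathcal J}$ be the projections onto $H_{\mathcal I}(1)$ and $H_{\mathcal J}(1)$. Let $Z_N$ be the projection onto all modes with $1+l\ge2^N$. Then $\|Z_NU\|\le\|Z_ND_2\|\le\exp(-c\,4^N)$. By (4.6),
$$U^NP_{\mathcal I}=Z_NU^NP_{\mathcal I},\qquad P_{\mathcal J}U^N=P_{\mathcal J}U^NZ_N .$$
Consequently, for $N\ge1$,
$$\|U^NP_{\mathcal I}\|+\|P_{\mathcal J}U^{N+1}\|\le2\exp(-c\,4^N). \tag{4.7}$$

If $\mathbb K=\mathbb C$, then $P_{\mathcal I}+P_{\mathcal J}=1$. Writing $U^{2N+1}=U^N(P_{\mathcal I}+P_{\mathcal J})U^{N+1}$ and using (4.7), we obtain (a).

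Let $\mathbb K=\mathbb R$ and $\mu=\langle Ue_0,e_0\rangle$. For $V=0$ the ground mode would be an eigenfunction of the period map with a positive eigenvalue. The comparison principle therefore gives $Ue_0\ge ce_0$, so $\mu>0$. By (4.6), the range of $(U-\mu)(1-P_{\mathcal J})$ lies in $H_{\mathcal I}(1)$. Hence
$$U^{2N+1}(U-\mu)=U^NP_{\mathcal I}(U-\mu)(1-P_{\mathcal J})U^{N+1}+U^N(U-\mu)P_{\mathcal J}U^{N+1},$$
and (4.7) gives $\|U^N(U-\mu)\|\le C\exp(-c\,2^N)$ for all $N$.

Summing the differences of consecutive terms shows that $\mu^{-N}U^N$ converges, at the rate claimed in (b), to an operator $\Pi$. Clearly $\Pi^2=\Pi$. By (4.7), $\Pi P_{\mathcal I}=P_{\mathcal J}\Pi=0$, and so
$$\Pi w=\Pi^2w=\langle w,\Pi^*e_0\rangle\,\Pi e_0 . \tag{4.8}$$
Since $U^Ne_0\in\mu^Ne_0+H_{\mathcal I}(1)$, we have $\langle\Pi e_0,e_0\rangle=1$. Thus $\Pi$ has rank one. $\square$

**Proof of Theorem 3.5.** *Part (a).* By parabolic scaling it suffices to treat one value of $T$. Take the real equation on $S^n$ constructed above.

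The function $h_0=\Pi^*e_0=\lim\mu^{-N}U^{*N}e_0$ is nonnegative and nonzero, and $U^*h_0=\mu h_0$. It generates a solution $h$ of the adjoint equation on $S^n\times\mathbb R$ with $h(0)=h_0$ and $h(t+T)=\mu^{-1}h(t)$. This solution is smooth, and it is positive by the strong maximum principle. Since $\nabla_g\log h$ is periodic, Lemma 2.1(b) yields a smooth periodic family $\Gamma(t)$ and a smooth periodic velocity $v$.

Let $u$ solve (1.1) with $f=0$, and let $w$ be the corresponding solution of (2.3). The mass of $u$ is $\langle w(0),h_0\rangle$. If it is zero, then $\Pi w(0)=0$ by (4.8), and
$$\|u(NT)\|\le C\mu^{-N}\|U^Nw(0)\|\le C\exp(-c\,2^N)\|u(0)\| .$$
The energy estimate extends this bound to intermediate times.

Thus the period map $\tilde U$ of the homogeneous equation has spectral radius zero on functions of mass zero, and $1-\tilde U$ is invertible there. For general $f$ the period map is affine, and it preserves mass by (1.2). It therefore has exactly one fixed point of each mass. Applying the decay estimate to $u-u_*$ proves (a).

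*Part (b).* Put $u=u_1-u_2$ and $N=\|\nabla_\Gamma u\|^2/\|u\|^2$. The transport formula gives
$$\tfrac12\tfrac{d}{dt}\|u\|^2=\langle\partial^\bullet u,u\rangle+O(\|u\|^2),\qquad\tfrac12\tfrac d{dt}\|\nabla_\Gamma u\|^2=-\langle\partial^\bullet u,\Delta_\Gamma u\rangle+O(\|\nabla_\Gamma u\|^2).$$
By periodicity the constants are uniform in time. The function $\xi=\Delta_\Gamma u+Nu$ is orthogonal to $u$, and $\partial^\bullet u=\Delta_\Gamma u-u\nabla_\Gamma\cdot v$. Hence
$$\tfrac12N'\le\frac{-\|\xi\|^2+C\|u\|\|\xi\|}{\|u\|^2}+CN\le C(1+N),\qquad(\log\|u\|)'\ge-N-C .$$
Integrating the first inequality and then the second proves the claim. $\square$

## 5. Appendix

We prove (4.1). The idea is that the product of the heat kernel and a kernel of low degree cannot be very small. It is also so concentrated near the diagonal that it consists almost entirely of high frequencies.

Let $\|B\|_{HS}=1$. The kernel $B(x,y)$ is a polynomial of degree at most $k$ in each variable. By (2.1), its $C^1$ norm is at most $k^C$. With $s=k^{-2n-10}$ put
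$$\Phi(x,y)=\overline{B(x,y)}\,p_s(x,y).$$
Then
$$\langle P\psi e^{-sA}\varphi P,B\rangle_{HS}=\iint\Phi(x,y)\,\psi(x)\varphi(y)\,dx\,dy .$$
So we must find a large coefficient of $\Phi$ in the orthonormal basis formed by products of profiles. Norms below are taken in $L^2(\mathcal M\times\mathcal M)$, and all estimates are uniform in $B$.

*A lower bound.* At the north pole $o$ we have $p_s(o,o)\ge e^{-s\lambda_0}e_0(o)^2\ge c$. The eigenfunction expansion and (2.1) bound the Lipschitz constant of $p_s$ by $k^C$. Thus $|p_s|\ge c$ on $B_{2r}(o)\times B_{2r}(o)$, with $r=k^{-C}$.

By the Remez inequality (2.1) in each variable, $|B|\ge k^{-Ck}$ at some point of $B_r(o)\times B_r(o)$. By the $C^1$ bound, half of this lower bound persists on a neighbourhood of radius $k^{-C'k}$. Therefore
$$\|\Phi\|\ge k^{-Ck}. \tag{5.1}$$

*Low degrees.* Let $d=k^{-n-4}$, so that $d^2/s=k^2$. By (2.2), the part of $\Phi$ in $\{|x-y|>d\}$ has norm at most $k^Ce^{-ck^2}$. By (5.1) this is $o(\|\Phi\|)$.

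If a function $\phi$ on $\mathcal M$ is supported in a ball of radius $d$, then by (2.1) and duality its projection onto the profiles of degree at most $k^{n+3}$ has norm at most
$$Ck^{(n+3)n/2}\|\phi\|_{1}\le C(k^{n+3}d)^{n/2}\|\phi\|_2=Ck^{-n/2}\|\phi\|_2 .$$
Apply this to the remaining part of $\Phi$, in each variable with the other fixed. It follows that the component of $\Phi$ having degree at most $k^{n+3}$ in at least one variable has norm $o(\|\Phi\|)$.

*Very high degrees.* Truncate the eigenfunction expansion of $p_s$ at degree $k^{n+7}-k$. Since $sk^{2n+14}=k^4$, this changes $\Phi$ by at most $k^Ce^{-ck^4}=o(\|\Phi\|)$. The result is a polynomial of degree at most $k^{n+7}$ in each variable. In the hemisphere cases it is even in $x_{n+1}$ and in $y_{n+1}$, because $B$ and $p_s$ have the same parity. It is thus a combination of products of profiles of degree at most $k^{n+7}$.

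For large $k$, the projection of $\Phi$ onto the span of the products $\psi(x)\varphi(y)$ with $\varphi,\psi\in\mathcal P$ therefore has norm at least $\frac12\|\Phi\|$. There are at most $k^C$ such products, so (5.1) gives (4.1). $\square$
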